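\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\Gr}{\mathcal Gr}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\ve}{\varepsilon}
\newcommand{\Zo}{\mathring Z}
\DeclareMathOperator{\val}{val}
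\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lc}{lc}

\title{The Mirkovi\'c--Vilonen basis is the theta basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Mirkovi\'c--Vilonen basis of the coordinate ring of the unipotent subgroup of a simple algebraic group is the theta basis of Gross, Hacking, Keel and Kontsevich. This equality was suggested by Baumann, Kamnitzer and Knutson, and it holds in every type.

As a consequence, the Mirkovi\'c--Vilonen basis contains all cluster monomials, as conjectured by Anderson and Kogan.

As an application, we show that it agrees with the dual semicanonical basis exactly in types $A_1$ through $A_4$. We also extend Dranowski's example of disagreement in type $A_5$ to an infinite family, on which we compute the change of basis.
\end{abstract}

\chapter*{Preface}

The geometric Satake correspondence of Mirkovi\'c and Vilonen \cite{MV} gives every irreducible representation of a simple group $G$ a basis indexed by algebraic cycles. Baumann, Kamnitzer and Knutson \cite{BKK} glued these bases into the MV basis $B(\Gr)=\{b_Z\}$ of the coordinate ring $\CC[U]$ of a maximal unipotent subgroup. Three other constructions compete with theirs:
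\begin{enumerate}
\item Lusztig's dual canonical basis, which comes from the quantum group;
\item in the simply-laced case, his dual semicanonical basis $B(\Lambda)=\{c_Y\}$, which comes from generic modules for the preprojective algebra;
\item the theta functions of Gross, Hacking, Keel and Kontsevich \cite{GHKK}, which count broken lines for the cluster structure on $\CC[U]$.
\end{enumerate}

Dranowski \cite{Dra} compared $B(\Gr)$ with $B(\Lambda)$, partly in joint work with Kamnitzer and Morton-Ferguson \cite[Appendix]{BKK}. By computing the ideal of an MV cycle in type $A_5$, she found a pair $(Z,Y)$ having the same polytope but different measures. A similar pair exists in type $D_4$ \cite{BKK,BGL}. In both cases the discrepancy resembles the one between a theta function and a generic basis vector in a rank two cluster algebra. This led the authors of \cite[\S1.5]{BKK} to suggest a positive answer to the following question, which also belongs to the mirror symmetry programme of Goncharov and Shen \cite{GS}.

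\begin{question}
Is the MV basis of $\CC[U]$ the theta basis?
\end{question}

We show that it is. Fix a reduced word for the longest element of the Weyl group, and write $k^+$ for the next position in the word that carries the same letter as position $k$.

\begin{maintheorem}[Theorem~\ref{thm:main}]\label{A}
Let $G$ be simple and simply connected, of any type. If $Z$ is the stable MV cycle with Lusztig datum $(n_k)$, then $b_Z$ is the theta function with $g$-vector $(n_k-n_{k^+})$. Every theta function that lies in $\CC[U]$ arises in this way.
\end{maintheorem}

Even the much weaker statement that $B(\Gr)$ contains the cluster monomials has been a conjecture, due to Anderson and Kogan \cite[Conjecture 5.1]{AK}. It was known in types $A_1$ through $A_3$, for flag minors, and for the initial clusters of certain reduced words; see \cite[\S1.3]{BDK} and \cite[Proposition 7.2]{BGL}. The most recent comparison we know of is that of Fell, Goertzen, Maltoni, Romanov and Zhang \cite{FGMRZ}, who prove that in type $A$ the dual canonical basis expands positively in the MV basis. Theorem~\ref{A} settles the conjecture, and tells us for which groups Dranowski's phenomenon occurs.

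\begin{maintheorem}[Corollary~\ref{cor:AK} and Theorem~\ref{thm:class}]\label{B}
The MV basis contains every cluster monomial. For simply-laced $G$, it equals the dual semicanonical basis if and only if $G$ has type $A_r$ with $r\le4$. For every other simply-laced $G$ there is a pair $(Z,Y)$ with equal polytopes and different measures.
\end{maintheorem}

We can also explain the original example without a computer. Let $(Z_k,Y_k)$ be the pair in type $A_5$ whose Lusztig datum is $k$ times that of the pair in \cite[\S6.4]{Dra}. Let $f$ be the product of the frozen variables attached to $\omega_2$ and $\omega_4$.

\begin{maintheorem}[Theorem~\ref{thm:cheb}]\label{C}
For every $k\ge0$,
\[
c_{Y_k}=\sum_{0\le j\le k/2}\binom kj f^{\,j}\,b_{Z_{k-2j}} .
\]
The measures of $Y_k$ and $Z_k$ differ for all $k\ge2$.
\end{maintheorem}

The counterexample of \cite[\S6.5]{Dra} is the image of the case $k=2$ under the map $\overline D$, which sends $b_Z$ to an equivariant multiplicity of $Z$.

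The proof of Theorem~\ref{A} has two halves. In Chapter~\ref{ch:rigid} we prove that the theta basis is determined by a few of its elements together with the \emph{vanishing} of certain structure constants. In Chapter~\ref{ch:fusion} we prove that the MV basis has this vanishing property. A point in the fusion of two MV cycles is a rational curve in the dual unipotent group. The exchange relations constrain the points where this curve leaves a cluster torus, and the valuations of those points trace out a pair of broken paths.

The idea of reading broken lines off a rational curve over a valued field is due to Keel and Yu \cite{KY}, and it guided Chapter~\ref{ch:fusion}. We do not use their results, because rigidity spares us from counting curves. Lemma~\ref{lem:disc} is a version of the tropical Menelaus relation \cite{Mik}. The passage from structure constants to Laurent expansions in Proposition~\ref{prop:pointed} follows Hernandez and Leclerc \cite{HL}.

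\chapter{Lusztig data, seeds and theta functions}

In this chapter we fix coordinates on the set of Lusztig data, and recall what we need about the cluster structure on $\CC[U]$ and its theta functions.

\section{Notation}

Let $G$ be a simple simply connected complex group, with simple roots $\alpha_i$, fundamental weights $\omega_i$ and maximal unipotent subgroup $U$. Put $a_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$, and choose positive integers $\kappa_i$ with $\kappa_ia_{ij}=\kappa_ja_{ji}$. The Langlands dual group $G^\vee$ has opposite maximal unipotent subgroups $U^\vee$ and $U^\vee_-$.

Fix a reduced word $(i_1,\dots,i_\ell)$ for the longest element $w_0$. Set $\sigma_k=s_{i_1}\cdots s_{i_k}$ and $\beta_k=\sigma_{k-1}\alpha_{i_k}$. We write $k^-$ and $k^+$ for the previous and next positions carrying the letter $i_k$, with $k^-=0$ or $k^+=\ell+1$ if there is none. Terms and factors indexed by $0$ or $\ell+1$ are omitted from formulas. The indices in $J=\{k\mid k^+\le\ell\}$ are \emph{mutable}, and the others are \emph{frozen}.

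\section{Three coordinate systems}

Let $M=\ZZ^\ell$, with standard basis $\ve_1,\dots,\ve_\ell$. To $g\in M$ we attach two further tuples $n,m\in\ZZ^\ell$ by
\begin{equation}\label{eq:coords}
g_k=n_k-n_{k^+},\qquad n_k=-m_k-m_{k^-}-\sum_{l<k<l^+}a_{i_ki_l}\,m_l .
\end{equation}
Both substitutions are triangular with diagonal entries $\pm1$, so $g=Em$ for a matrix $E\in GL_\ell(\ZZ)$. We call $n$ the \emph{Lusztig datum} of $g$, and put $M_+=\{g\in M\mid n\in\NN^\ell\}$. Since $n_k=g_k+g_{k^+}+\cdots$, the set $M_+$ contains $\NN^\ell$, and any $g$ can be moved into $M_+$ by increasing its frozen coordinates.

For $k\in J$ define
\begin{equation}\label{eq:vk}
v_k=\ve_{k^-}-\ve_{k^+}+\sum_{l<k<l^+<k^+}a_{i_li_k}\,\ve_l-\sum_{k<l<k^+<l^+}a_{i_li_k}\,\ve_l ,
\end{equation}
and let $v_k^\vee$ be given by the same formula for the transposed Cartan matrix. For $d\in\ZZ^J$, and for $q$ in $\RR^\ell$ or in $\RR^J$, put
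\[
v(d)=\sum_{k\in J}d_kv_k,\qquad \langle d,q\rangle=\sum_{k\in J}\kappa_{i_k}d_kq_k .
\]

\begin{lemma}\label{lem:linear}
\begin{enumerate}
\item[(i)] For $k\in J$, the $k$th column of $E$ is $v_k$ and the $k$th row of $E$ is $-v_k^\vee$.
\item[(ii)] We have $\langle d,v(e)\rangle=-\langle e,v(d)\rangle$. In particular $\langle d,v(d)\rangle=0$.
\item[(iii)] The $v_k$ are linearly independent. For $0\ne d\in\NN^J$, the last nonzero coordinate of $v(d)$ is negative, and the Lusztig datum of $v(d)$ has at least two negative entries.
\end{enumerate}
\end{lemma}

\begin{proof}
If $m=\ve_k$ with $k\in J$, then
\[
n=-\ve_k-\ve_{k^+}-\sum_{k<l<k^+}a_{i_li_k}\ve_l .
\]
Taking the differences $n_l-n_{l^+}$ gives $v_k$. Subtracting the expression for $n_{k^+}$ in Equation~\ref{eq:coords} from the one for $n_k$ gives the $k$th row. This proves (i), and (ii) is read off Equation~\ref{eq:vk}.

The last nonzero coordinate of $v_k$ is $-1$, in position $k^+$, and these positions are distinct. This gives the first two claims of (iii). By the displayed formula, the Lusztig datum of $v(d)$ is negative in positions $\min\{k\mid d_k>0\}$ and $\max\{k^+\mid d_k>0\}$.
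\end{proof}

\section{The cluster structure on $\CC[U]$}

Let $x_k\in\CC[U]$ be the flag minor $\Delta_{\omega_{i_k},\sigma_k\omega_{i_k}}$, and write $x^g=\prod x_k^{g_k}$.

\begin{theorem}\label{thm:cluster}
\begin{enumerate}
\item[(i)] The $x_k$ are pairwise coprime in $\CC[U]$. They identify the open set $\{x_1\cdots x_\ell\ne0\}$ with $(\CC^\times)^\ell$.
\item[(ii)] The ring $\CC[U]$ is the cluster algebra, with frozen variables not inverted, of the seed with cluster $(x_k)$ and exchange matrix $(v_k)_{k\in J}$. In particular, for $k\in J$, the function $x^{v_k}$ equals $-1$ at any point where $x_k$ vanishes and no other $x_l$ does.
\item[(iii)] There are cluster variables $\xi_1,\dots,\xi_\ell$, the dual root vectors, such that $x_k-x_{k^-}\xi_k\in\CC[\xi_1,\dots,\xi_{k-1}]$ for all $k$.
\end{enumerate}
\end{theorem}

The torus chart is the Chamber Ansatz of \cite{BZ}, and the $x_k$ cut out distinct translates of Schubert divisors. The seed is that of \cite{BFZ}. Parts (ii) and (iii) are \cite[Theorems A and B]{GY} at $q=1$; the simply-laced case is in \cite{GLS11}. The last sentence of (ii) is the exchange relation.

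We will also apply the theorem to the simply connected cover of $G^\vee$. Its flag minors are denoted $A_k\in\CC[U^\vee]$, and its exchange matrix is $(v_k^\vee)$. Explicitly, $A_k(y)=\zeta_k^*(y\zeta_k)$. Here $\zeta_k$ is the extremal vector of weight $\sigma_k\omega^\vee_{i_k}$ in a fundamental representation, and $\zeta_k^*$ is the coefficient of the highest weight vector.

\begin{example}\label{eg:sl3}
Let $G=SL_3$, with reduced word $(1,2,1)$. Then $J=\{1\}$ and $v_1=\ve_2-\ve_3$. The only non-initial cluster variable is $\xi_3=(x_3+x_2)/x_1=x^{\ve_3-\ve_1}(1+x^{v_1})$.
\end{example}

\section{Theta functions}

A \emph{pointed family} is a collection $(f_g)_{g\in M}$ of formal Laurent series of the form
\[
f_g=x^g\Big(1+\sum_{0\ne d\in\NN^J}c_{g,d}\,x^{v(d)}\Big).
\]
Any series supported on finitely many sets $g+v(\NN^J)$ has a unique expansion in such a family. In particular there are structure constants $\alpha_d(g,g')$ with
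\[
f_gf_{g'}=\sum_{d\in\NN^J}\alpha_d(g,g')\,f_{g+g'+v(d)} .
\]

Since the $v_k$ are independent, our seed satisfies the injectivity assumption of \cite{GHKK}, with $\epsilon_{kl}=(v_k)_l$. It therefore has a scattering diagram and broken lines. We need only the following features of a broken line. It is a piecewise straight path in $\RR^\ell$, each piece of which carries an exponent in $M$ equal to minus its velocity. At a bend, the exponent increases by $v(e)$ for some $0\ne e\in\NN^J$, and the path crosses the hyperplane $e^\perp=\{\langle e,\cdot\rangle=0\}$ transversally.

\begin{theorem}[{\cite[Corollary 3.9, Theorem 4.9, Proposition 6.4]{GHKK}}]\label{thm:GHKK}
The theta functions $(\vartheta_g)_{g\in M}$, expanded in the initial seed, form a pointed family with the following properties.
\begin{enumerate}
\item[(i)] We have $\vartheta_g=x^g$ for $g\in\NN^\ell$, and every cluster monomial is a theta function.
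\item[(ii)] Put $g''=g+g'+v(d)$, and take a generic point $q$ sufficiently close to $g''$. Then $\alpha_d(g,g')$ is a weighted count of pairs of broken lines ending at $q$, with initial exponents $g$ and $g'$, whose final exponents add up to $g''$.
\end{enumerate}
\end{theorem}

Part (ii) is stated there for principal coefficients, and its proof uses only the injectivity assumption.

\chapter{Background on MV cycles}

In this chapter we recall how to parametrize MV cycles by Lusztig data and how to multiply the resulting basis vectors.

\section{MV cycles from Lusztig data}

Let $\cO=\CC[[t]]$, $\cK=\CC((t))$ and $\Gr=G^\vee(\cK)/G^\vee(\cO)$. A weight $\mu$ of $G$ gives a point $L_\mu\in\Gr$. Put $S_w^\mu=(wU^\vee w^{-1})(\cK)L_\mu$, and write $S^\mu_+$ and $S^\mu_-$ for $w=1$ and $w=w_0$. As in \cite{BKK}, a \emph{stable MV cycle} of weight $\nu$ is an irreducible component of $\overline{S_+^0\cap S_-^{-\nu}}$.

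For $y\in U^\vee(\cK)$ we write $[y]=y^{-1}L_0\in S_+^0$. The inverse converts to the left quotient used in \cite{Kam}. The integer
\[
D_k([y])=\val(y\zeta_k)
\]
depends only on $[y]$. If $L\in S^0_+$ lies in $S_{\sigma_k}^{-\mu_k}$ for each $k$, then $D_k(L)=\langle\mu_k,\sigma_k\omega_{i_k}^\vee\rangle$. Moreover $\mu_k-\mu_{k-1}=n_k\beta_k$, where $n$ is obtained from $m=(D_k(L))$ by Equation~\ref{eq:coords}.

\begin{theorem}[{\cite[Theorems 4.2 and 4.5]{Kam}}]\label{thm:Kam}
Let $g\in M_+$, with associated tuples $n$ and $m$.
\begin{enumerate}
\item[(i)] The locally closed set $\Zo_g=\{L\in S_+^0\mid D_k(L)=m_k\text{ for all }k\}$ is irreducible. Its closure $Z_g$ is a stable MV cycle of weight $\nu=\sum n_k\beta_k$. Every stable MV cycle arises from exactly one $g$.
\item[(ii)] If $y\in U^\vee(\cK)$ satisfies $\val A_k(y)=m_k$ for all $k$, then $[y]\in\Zo_g$.
\end{enumerate}
\end{theorem}

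By the Chamber Ansatz, the hypothesis in (ii) says that the factorization parameters of $y$ used in \cite{Kam} have valuations $n_k$. That paper sets $G_2$ aside only for the tropical Pl\"ucker relations, which play no part in these two theorems.

We write $b_g$ for $b_{Z_g}$. For frozen $k$ we have $m_k=\langle\nu,w_0\omega_{i_k}^\vee\rangle$, which depends only on $\nu$, and does so linearly.

\begin{lemma}\label{lem:minor}
For every $k$ we have $b_{\ve_k}=x_k$.
\end{lemma}

\begin{proof}
Put $\lambda=\omega_{i_k}$. By \cite[Remark 2.10 and Proposition 6.1]{BKK}, $x_k$ is the basis vector of $t^{-\lambda}W$, where $W$ is the unique MV cycle of type $\lambda$ and weight $\sigma_k\lambda$. This cycle is the closure of
\[
U^\vee_-(\cO)L_{\sigma_k\lambda}=(U^\vee_-\cap\sigma_kU^\vee\sigma_k^{-1})(\cO)L_{\sigma_k\lambda}.
\]
For $j\ge k$ this orbit lies in $S_{\sigma_j}^{\sigma_k\lambda}$. For $j\le k$ its closure contains $L_{\sigma_j\lambda}$, so it meets the open subset $S_{\sigma_j}^{\sigma_j\lambda}\cap\overline{\Gr^\lambda}$ of the spherical Schubert variety $\overline{\Gr^\lambda}$.

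A generic point of $t^{-\lambda}W$ therefore has $\mu_j=\lambda-\sigma_{\min(j,k)}\lambda$. So $n_j=1$ if $j\le k$ and $i_j=i_k$, and $n_j=0$ otherwise. This is the Lusztig datum of $\ve_k$.
\end{proof}

Since $U^\vee$ is unipotent, each $L\in S_+^0$ equals $[y_L]$ for a unique morphism $y_L:\mathbb P^1\setminus\{0\}\to U^\vee$ with $y_L(\infty)=1$.

\begin{lemma}\label{lem:generic}
Let $g\in M_+$.
\begin{enumerate}
\item[(i)] If $[y]\in\Zo_g$ and $h\in U^\vee$, then $\val A_k(hy)\ge m_k$. For fixed $y$, equality holds for generic $h$.
\item[(ii)] Let $c_k(L,h)$ be the coefficient of $t^{m_k}$ in $A_k(hy_L)$. The functions $c_1,\dots,c_\ell$ on $\Zo_g\times U^\vee$ are algebraically independent.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $y\zeta_k=t^{m_k}(z+O(t))$ with $z\ne0$. Then $A_k(hy)=t^{m_k}(\zeta_k^*(hz)+O(t))$. The translates of $\zeta_k^*$ under $U^\vee$ span the dual representation, which gives (i).

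For (ii), take any $c\in(\CC^\times)^\ell$. By Theorem~\ref{thm:cluster}(i) there is $y\in U^\vee(\cK)$ with $A_k(y)=c_kt^{m_k}$ for all $k$. By Theorem~\ref{thm:Kam}(ii), $L=[y]$ lies in $\Zo_g$. Write $y=h(t)y_L$ with $h(t)\in U^\vee(\cO)$. Then $c_k(L,h(0))=c_k$ for all $k$. So the map $(c_1,\dots,c_\ell)$ is dominant.
\end{proof}

\section{Products from fusion}

Let $\cS$ be the ind-variety of pairs $(s,y)$, where $s\in\CC$ and $y:\mathbb P^1\setminus\{0,s\}\to U^\vee$ is a morphism with $y(\infty)=1$. Expanding $y$ at its poles identifies the fibre of $\cS$ over $s\ne0$ with $S^0_+\times S^0_+$, and the fibre over $0$ with $S^0_+$. Thus $\cS$ is the Beilinson--Drinfeld Grassmannian of $U^\vee$.

Given $g,g'\in M_+$, let $\cX\subset\cS$ be the closure of $\CC^\times\times\Zo_g\times\Zo_{g'}$. It is an irreducible variety. Let $\cX_0$ be its scheme-theoretic fibre over $s=0$.

\begin{theorem}[{\cite[Theorems 1.3(iii) and 7.11]{BKK}}]\label{thm:fusion}
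The product $b_gb_{g'}$ is a combination of those $b_{g''}$ whose weight is the sum of the weights of $Z_g$ and $Z_{g'}$. The coefficient of such a $b_{g''}$ is zero unless $\Zo_{g''}\subset\cX_0$. In that case $\Zo_{g''}$ is dense in a component of $\cX_0$, and the coefficient is the multiplicity of this component.
\end{theorem}

In \cite{BKK} the closure is taken in the Beilinson--Drinfeld Grassmannian of $G^\vee$. Since $\cS$ is locally closed there, $\cX$ is an open subset of that closure. Since $\Zo_{g''}\subset S^0_+$, the multiplicities are the same.

\chapter{Comparing pointed families}\label{ch:rigid}

In this chapter we forget the weights that broken lines carry and retain only their shapes. We show that the resulting vanishing conditions leave almost no freedom in a pointed family.

\section{Broken paths}

Let $\bar g\in\RR^J$ denote the mutable part of $g\in\RR^\ell$. In this chapter all hyperplanes $e^\perp$ are taken in $\RR^J$. We say that $g$ lies in a subset of $\RR^J$ if $\bar g$ does.

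\begin{definition}\label{def:path}
A \emph{broken path} from $g\in M$ to $q\in\RR^J$ consists of $p\ge0$ vectors $d^1,\dots,d^p\in\NN^J\setminus\{0\}$ and points $q^1,\dots,q^p,q^{p+1}=q$ of $\RR^J$, subject to the following conditions. With $g^j=g+v(d^1+\dots+d^j)$, we require for $1\le j\le p$ that
\[
\langle d^j,q^j\rangle=0,\qquad\langle d^j,g^j\rangle\ne0,\qquad q^j-q^{j+1}\in\RR_{>0}\,\bar g^j .
\]
The \emph{content} of the path is $d^1+\dots+d^p$.
\end{definition}

\begin{definition}\label{def:adm}
Let $g,g'\in M$ and $d\in\NN^J$, and put $g''=g+g'+v(d)$. The triple $(g,g',d)$ is \emph{admissible} if there is a point $q\in\RR^J$ such that
\begin{enumerate}
\item[(i)] $\langle e,q\rangle$ has the same sign as $\langle e,g''\rangle$ whenever $0<e\le d$ and $\langle e,g''\rangle\ne0$;
\item[(ii)] there are broken paths from $g$ to $q$ and from $g'$ to $q$ whose contents add up to $d$.
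\end{enumerate}
A pointed family is \emph{admissible} if $\alpha_d(g,g')\ne0$ only for admissible triples.
\end{definition}

Here $0<e\le d$ means that $e\in\NN^J$ is nonzero and bounded by $d$ coordinatewise. Admissibility of a triple depends only on $\bar g$, $\bar g'$ and $d$. A broken line projects to a broken path, so the theta functions form an admissible family by Theorem~\ref{thm:GHKK}(ii).

Fix $d\ne0$, and consider the finite arrangement $\mathcal H_d$ of hyperplanes $e^\perp$ with $0<e\le d$. A \emph{region} is a nonempty intersection of open half-spaces bounded by some of these hyperplanes. A \emph{chamber} is a region that meets none of them. We call $g$ \emph{deep} in a region $\Omega$ if $g+v(e)$ lies in $\Omega$ for all $0\le e\le d$.

\begin{lemma}\label{lem:vanish}
Let $d\ne0$. The triple $(g,g',d)$ is not admissible in any of the following cases.
\begin{enumerate}
\item[(a)] Both $g$ and $g'$ lie in $\NN^\ell$.
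\item[(b)] We have $\bar g'=0$.
\item[(c)] For some chamber $C$, $g'$ is deep in $C$ and $g+v(d)$ lies in the closure of $C$.
\item[(d)] Both $g$ and $g'$ are deep in a region $\Omega$ that meets exactly one hyperplane of $\mathcal H_d$, and this hyperplane is not $d^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $q$ and the two paths exist. We use repeatedly that $\langle e,v(e)\rangle=0$.

(a) At least one of the paths bends. Take such a path, say from $g$, and put $e^j=d^1+\dots+d^j$. Then
\[
\langle e^j,g^j\rangle=\langle e^j,g\rangle\ge\langle d^1,g\rangle>0,
\]
because $\langle d^1,g\rangle=\langle d^1,g^1\rangle$ is nonzero. Hence $\langle e^j,q^{j+1}\rangle<\langle e^j,q^j\rangle=\langle e^{j-1},q^j\rangle$, and so $\langle e^p,q\rangle<0$. Adding over the two paths gives $\langle d,q\rangle<0$. But $\langle d,g''\rangle=\langle d,g+g'\rangle\ge\langle d^1,g\rangle>0$, which contradicts condition (i).

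(b) The path from $g'$ cannot bend, since a first bend would need $\langle d^1,g'\rangle\ne0$. So the path from $g$ has content $d$, and $\bar g^p=\bar g''$. Then $\langle d^p,g''\rangle\ne0$, and $q^p\in q+\RR_{>0}\bar g''$ lies on $(d^p)^\perp$. This contradicts condition (i).

(c) The exponent $g''$ lies in $C$, so $q\in C$. Every exponent along the path from $g'$ lies in $C$, so any bend of that path would lie in $C$. Therefore it has no bend, and the path from $g$ has content $d$. Its last bend lies in $q+\RR_{>0}\,\overline{g+v(d)}\subset C$, which is impossible.

(d) As in (c), $q$ and all the bends of both paths lie in $\Omega$. So every $(d^j)^\perp$ is the one hyperplane that meets $\Omega$. All the $d^j$ are then proportional, and that hyperplane is $d^\perp$.
\end{proof}

\section{Rigidity}

\begin{proposition}\label{prop:rigid}
Let $(f_g)$ and $(f'_g)$ be admissible pointed families. Suppose that $f_g=f'_g$ for all $g\in\NN^\ell$, and for $g=\ve_{j^+}-\ve_j$ with $j\in J$. Then $f_g=f'_g$ for all $g\in M$.
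\end{proposition}

\begin{proof}
Write $f'_g=f_g+\sum_{d\ne0}\gamma_d(g)f_{g+v(d)}$. Suppose that some function $\gamma_d$ is nonzero. Choose such a $d$ with $\sum d_k$ minimal, and put $\gamma=\gamma_d$. Let $\alpha$ and $\alpha'$ be the structure constants of the two families. Computing the coefficient of $f_{g+g'+v(d)}$ in $f'_gf'_{g'}$ in two ways gives
\[
\gamma(g)+\gamma(g')+\alpha_d(g,g')=\alpha'_d(g,g')+\gamma(g+g').
\]
Therefore
\begin{equation}\label{eq:additive}
\gamma(g+g')=\gamma(g)+\gamma(g')\quad\text{whenever $(g,g',d)$ is not admissible.}
\end{equation}

The elements deep in a region form a subsemigroup of $M$ which generates $M$ as a group. An additive function on this subsemigroup extends uniquely to a homomorphism $M\to\CC$.

Let $C$ be a chamber. By Lemma~\ref{lem:vanish}(c) and Equation~\ref{eq:additive}, $\gamma$ agrees with a homomorphism $\lambda_C$ on the elements deep in $C$. Now let $g$ be any element such that $g+v(d)$ lies in the closure of $C$. Choose $g'$ so that both $g'$ and $g+g'$ are deep in $C$. Lemma~\ref{lem:vanish}(c) applies again, and gives
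\begin{equation}\label{eq:linear}
\gamma(g)=\gamma(g+g')-\gamma(g')=\lambda_C(g).
\end{equation}

Next let $C$ and $C'$ be chambers separated by a single hyperplane other than $d^\perp$. The remaining hyperplanes cut out a region $\Omega$ containing both. By Lemma~\ref{lem:vanish}(d), $\gamma$ agrees with a homomorphism on the elements deep in $\Omega$. These include the elements deep in $C$ or in $C'$, so $\lambda_C=\lambda_{C'}$.

Any two chambers on the same side of $d^\perp$ are joined by a chain of such pairs. So $\lambda_C$ takes one value $\lambda_+$ on the positive side and one value $\lambda_-$ on the negative side. Since $\langle d,v(d)\rangle=0$, Equation~\ref{eq:linear} becomes
\[
\gamma(g)=\lambda_+(g)\ \text{ if }\langle d,g\rangle\ge0,\qquad
\gamma(g)=\lambda_-(g)\ \text{ if }\langle d,g\rangle\le0 .
\]

By hypothesis $\gamma$ vanishes on $\NN^\ell$, so $\lambda_+=0$. Hence $\lambda_-$ vanishes on the corank one sublattice $\{\langle d,g\rangle=0\}$. Let $j$ be the largest index with $d_j>0$. The element $g=\ve_{j^+}-\ve_j$ has $\langle d,g\rangle<0$ and $\gamma(g)=0$, so $\lambda_-=0$ as well. Thus $\gamma=0$, a contradiction.
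\end{proof}

\chapter{Broken paths from fusion}\label{ch:fusion}

In this chapter we show that the MV basis extends to an admissible pointed family, and deduce our main theorem.

\section{Setup}

Fix $g,g'\in M_+$, with associated tuples $m,m'$, and let $\cX$ be their fusion family. We write a point of $\cX\times U^\vee$ as $(s,y,h)$.

\begin{lemma}\label{lem:F}
There are polynomials $F_k(t)$ of degree at most $-m_k-m'_k$, whose coefficients are regular functions on $\cX\times U^\vee$, such that
\[
A_k(hy(t))=t^{m_k}(t-s)^{m'_k}F_k(t).
\]
At the generic point of $\cX\times U^\vee$, the $F_k$ are pairwise coprime and vanish at neither $0$ nor $s$.
\end{lemma}

\begin{proof}
Let $(s,y)\in\CC^\times\times\Zo_g\times\Zo_{g'}$, and apply Lemma~\ref{lem:generic}(i) at $t=0$ and at $t=s$. It shows that $F_k$ is a polynomial, which for generic $h$ vanishes at neither point. Divisibility by a monic polynomial is a closed condition, so $F_k$ is a polynomial over all of $\cX\times U^\vee$. The degree bound holds because $y$ is regular at infinity.

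For $k\ne l$, the locus $\{A_k=A_l=0\}$ has codimension at least two in $U^\vee$. With $y$ fixed, the pairs $(h,t)$ for which $hy(t)$ lies in this locus form a set of dimension at most $\ell-1$. So a generic $h$ occurs in no such pair.
\end{proof}

\section{The leading term}

\begin{proposition}\label{prop:one}
The coefficient of $b_{g+g'}$ in $b_gb_{g'}$ is $1$.
\end{proposition}

\begin{proof}
Let $\cV$ be the variety of tuples $(s,F_1,\dots,F_\ell)$, where $F_k$ is a polynomial of degree at most $-m_k-m'_k$ and $F_k(0)F_k(s)\ne0$. It is irreducible and smooth over the $s$-line.

Each $F_k$ is invertible in the formal neighbourhood of the divisor $t(t-s)=0$. By Theorem~\ref{thm:cluster}(i), the equations $A_k=t^{m_k}(t-s)^{m'_k}F_k$ therefore define a map from the punctured neighbourhood to $U^\vee$. Its class in the Beilinson--Drinfeld Grassmannian gives a morphism $\phi:\cV\to\cS$ over the $s$-line. By Theorem~\ref{thm:Kam}(ii), $\phi$ sends the part where $s\ne0$ into $\CC^\times\times\Zo_g\times\Zo_{g'}$. Hence $\phi(\cV)\subset\cX$.

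Let $L\in\Zo_{g+g'}$. By Lemma~\ref{lem:generic}(i) we can choose $h$ such that $A_k(hy_L)=t^{m_k+m'_k}F_k$ with $F_k(0)\ne0$ for all $k$. Then $(0,L)=\phi(0,F)$. This shows that $\Zo_{g+g'}\subset\cX_0$.

Keep one such pair $(L,h)$. The polynomials of Lemma~\ref{lem:F}, evaluated at this $h$, define a morphism $\psi:\cX^\circ\to\cV$ on an open neighbourhood $\cX^\circ$ of $(0,L)$. The composite $\phi\circ\psi$ is the inclusion of $\cX^\circ$. So the scheme $\cX_0\cap\cX^\circ$ is a retract of an open subset of the smooth fibre $\cV_0$, and is therefore reduced. By Theorem~\ref{thm:fusion} the coefficient is $1$.
\end{proof}

\section{Equations for the roots}

For this section and the next, suppose that $b_{g''}$ occurs in $b_gb_{g'}$. Let $m''$ be the tuple associated to $g''$.

The subvariety $\Zo_{g''}\times U^\vee$ has codimension one in $\cX\times U^\vee$. Choose a discrete valuation ring of the function field that dominates its local ring, and let $K$ be an algebraic closure of the residue field. The completion of this ring embeds over $\CC$ in the algebraically closed field of Puiseux series
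\[
\LL=\bigcup_{N\ge1}K((s^{1/N})).
\]
For $z\in\LL^\times$, let $\ord z\in\QQ$ be its order in $s$ and $\lc z\in K^\times$ its leading coefficient. We now regard the $F_k$ as polynomials over $\LL$. Their coefficients have nonnegative order, and they satisfy the generic conclusions of Lemma~\ref{lem:F}.

Setting $s=0$ takes us to the generic point of $\Zo_{g''}\times U^\vee$. By Lemma~\ref{lem:generic}, $F_k$ reduces there to
\[
c_kt^{d_k}+(\text{higher powers of }t),\qquad d_k=m''_k-m_k-m'_k\ge0,
\]
where $c_1,\dots,c_\ell\in K$ are algebraically independent over $\CC$. Weights add, so $d_k=0$ for frozen $k$. Thus $d\in\NN^J$, and Lemma~\ref{lem:linear}(i) gives
\[
g''=g+g'+v(d).
\]

By its Newton polygon, $F_k$ has exactly $d_k$ roots of positive order, counted with multiplicity. Call them the \emph{roots of colour $k$}, and let $\Sigma_k$ be their multiset. Then
\[
F_k(t)=\varphi_k(t)\prod_{a\in\Sigma_k}(t-a),
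\]
where $\varphi_k(z)$ has order $0$ and leading coefficient $c_k$ for every $z$ of positive order. No root equals $0$ or $s$, and roots of different colours are distinct.

Let $a\in\Sigma_k$. At the point $hy(a)\in U^\vee(\LL)$, the minor $A_k$ vanishes and no other $A_l$ does. By Theorem~\ref{thm:cluster}(ii) for $G^\vee$ and Lemma~\ref{lem:linear}(i), we have $\prod_lA_l^{E_{kl}}=-1$ there. Since $E_{kk}=0$, this reads
\begin{equation}\label{eq:roots}
\prod_{l}\varphi_l(a)^{E_{kl}}\cdot a^{g_k}(a-s)^{g'_k}\prod_{l\in J\setminus\{k\}}\ \prod_{b\in\Sigma_l}(a-b)^{(v_l)_k}=-1 .
\end{equation}

\begin{example}
Continuing Example~\ref{eg:sl3}, take $g=\ve_1$, $g'=\ve_3-\ve_1$ and $g''=\ve_2$. There is one root, and to leading order Equation~\ref{eq:roots} says $c\,a/(a-s)=-1$ for a generic constant $c$. So $a\approx s/(1+c)$. If we give $c$ a nonzero valuation, then $a$ is closer to one of the poles $0$ and $s$ than the poles are to each other. The path attached to that pole is the one that will bend.
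\end{example}

\section{From roots to paths}

Choose $\theta\in\RR^\ell$ such that $1,\theta_1,\dots,\theta_\ell$ are linearly independent over $\QQ$. Because the $c_l$ are algebraically independent, there is a real valuation $w$ on $K$, trivial on $\CC$, with $(w(c_l))_l=E^{-1}\theta$. For a positive rational number $\eta$, consider the homomorphism
\[
\LL^\times\to\RR,\qquad z\mapsto\ord z+\eta\,w(\lc z).
\]
Let $\Sigma$ be the multiset consisting of $0$, $s$ and the roots of all colours. For $z,z'\in\Sigma$, let $\rho(z,z')$ be the value of this homomorphism on $z-z'$, or $\infty$ if $z=z'$. Note that $\rho$ is symmetric and $\rho(0,s)=1$. Put
\[
q=\bar g''+\eta\bar\theta .
\]
By the choice of $\theta$, we have $\langle e,q\rangle\ne0$ for every nonzero $e\in\ZZ^J$.

We take $\eta$ small enough that the following hold.
\begin{enumerate}
\item[(1)] $\rho(z,z'')\ge\min(\rho(z,z'),\rho(z',z''))$ for all $z,z',z''\in\Sigma$.
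\item[(2)] The point $q$ satisfies condition (i) of Definition~\ref{def:adm}.
\item[(3)] $\rho(a,0)\langle e,g''\rangle+\eta\langle e,\theta\rangle\ne0$ for every root $a$ and all $0<e\le d$.
\end{enumerate}
For (1), observe that $(\ord,\,w\circ\lc)$ is a valuation with values in the lexicographically ordered group $\QQ\times\RR$, and that only finitely many comparisons are involved. For (3), observe that $\rho(a,0)$ tends to $\ord a>0$ as $\eta\to0$, and that $\langle e,\theta\rangle\ne0$.

Set $\chi(0)=\bar g$, $\chi(s)=\bar g'$, and $\chi(a)=\bar v_k$ for $a\in\Sigma_k$. These vectors add up to $\bar g''$. Applying our homomorphism to Equation~\ref{eq:roots} gives
\begin{equation}\label{eq:trop}
\eta\theta_k+\sum_{z\in\Sigma\setminus\Sigma_k}\rho(a,z)\,\chi(z)_k=0\qquad(a\in\Sigma_k).
\end{equation}
For $z\in\Sigma$ and $r\in\RR$, define
\[
\Gamma(z,r)=\eta\bar\theta+\sum_{z'\in\Sigma}\min(r,\rho(z,z'))\,\chi(z')\in\RR^J .
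\]
By (1), $\Gamma(z,r)=\Gamma(z',r)$ whenever $\rho(z,z')\ge r$. The \emph{content} of a collection of roots is the vector in $\NN^J$ that counts them by colour.

\begin{lemma}\label{lem:disc}
Let $a$ be a root and $r=\max(\rho(a,0),\rho(a,s))$. Let $\Delta$ be the collection of roots $b$ with $\rho(a,b)>r$, and let $e$ be its content. Then $\langle e,\Gamma(a,r)\rangle=0$.
\end{lemma}

\begin{proof}
Let $b\in\Delta$ have colour $k$. For $z\in\Sigma\setminus\Delta$ we have $\rho(b,z)=\rho(a,z)\le r$. Also $\chi(z)_k=0$ for $z\in\Sigma_k$. So Equation~\ref{eq:trop} for $b$ can be rewritten as
\[
\Gamma(a,r)_k=-\sum_{l\ne k}\ \sum_{b'\in\Delta\cap\Sigma_l}\big(\rho(b,b')-r\big)(v_l)_k .
\]
Multiply by $\kappa_{i_k}$ and sum over $b\in\Delta$. The left side becomes $\langle e,\Gamma(a,r)\rangle$. On the right, the terms for $(b,b')$ and $(b',b)$ cancel by Lemma~\ref{lem:linear}(ii).
\end{proof}

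\begin{proposition}\label{prop:adm}
The triple $(g,g',d)$ is admissible.
\end{proposition}

\begin{proof}
By (1), each root $a$ is of exactly one of three kinds:
\[
\rho(a,0)=\rho(a,s)\le1,\qquad\rho(a,0)>1=\rho(a,s),\qquad\rho(a,s)>1=\rho(a,0).
\]

Suppose there is a root of the first kind, and choose one, $a$, with $r=\rho(a,0)$ minimal. Every $z\in\Sigma$ has $\rho(0,z)\ge r$, so $\Gamma(a,r)=\Gamma(0,r)=\eta\bar\theta+r\bar g''$. Then Lemma~\ref{lem:disc} contradicts (3). So there are no roots of the first kind, and $\Gamma(0,1)=\Gamma(s,1)=q$.

Let $r_1>\dots>r_p>1$ be the values of $\rho(a,0)$ on roots of the second kind, and set $r_{p+1}=1$. Let $d^j$ be the content of the roots with $\rho(a,0)=r_j$. Put $q^j=\Gamma(0,r_j)$ and $g^j=g+v(d^1+\dots+d^j)$. We claim that these data form a broken path from $g$ to $q$.

On the interval $[r_{j+1},r_j]$ the function $\Gamma(0,\cdot)$ has slope $\bar g^j$, so
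\begin{equation}\label{eq:step}
q^j-q^{j+1}=(r_j-r_{j+1})\,\bar g^j .
\end{equation}
The roots with $\rho(a,0)=r_j$ are partitioned into collections $\Delta$ as in Lemma~\ref{lem:disc}, and $\Gamma(a,r_j)=q^j$ for each such root. Summing over these collections gives $\langle d^j,q^j\rangle=0$.

It remains to check that $\langle d^j,g^j\rangle\ne0$. Consider the statement
\begin{quote}
$(*_j)$\quad no nonzero $e\in\ZZ^J$ satisfies $\langle e,g^j\rangle=\langle e,q^{j+1}\rangle=0$.
\end{quote}
It implies what we want: if $\langle d^j,g^j\rangle$ were zero, then Equation~\ref{eq:step} would give $\langle d^j,q^{j+1}\rangle=0$. We prove $(*_j)$ by descending induction. The statement $(*_p)$ holds by the choice of $q$.

Assume $(*_j)$, and suppose that $\langle e,g^{j-1}\rangle=\langle e,q^j\rangle=0$. The vector
\[
\langle d^j,g^j\rangle\,e-\langle e,g^j\rangle\,d^j\in\ZZ^J
\]
pairs to zero with $g^j$ and with $q^j$, hence also with $q^{j+1}$. So it vanishes, and $e$ is a rational multiple of $d^j$. Since $\langle d^j,g^{j-1}\rangle=\langle d^j,g^j\rangle\ne0$, we get $e=0$. This proves $(*_{j-1})$, and with it the claim.

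In the same way, $\Gamma(s,\cdot)$ and the roots of the third kind give a broken path from $g'$ to $q$. Every root is used once, so the two contents add up to $d$.
\end{proof}

\section{Equal bases}

Propositions~\ref{prop:one} and~\ref{prop:adm} say that, for $g,g'\in M_+$,
\begin{equation}\label{eq:product}
b_gb_{g'}=b_{g+g'}+\sum_{d\ne0}\alpha_d(g,g')\,b_{g+g'+v(d)},
\end{equation}
where the sum is finite and involves only admissible triples.

\begin{proposition}\label{prop:pointed}
The MV basis $(b_g)_{g\in M_+}$ extends to an admissible pointed family $(b_g)_{g\in M}$ of Laurent polynomials. We have $b_g=x^g$ for $g\in\NN^\ell$.
\end{proposition}

\begin{proof}
Equation~\ref{eq:product} and Lemmas~\ref{lem:minor} and~\ref{lem:vanish}(a) give $b_g=x^g$ for $g\in\NN^\ell$.

Let $g\in M_+$. By Theorem~\ref{thm:cluster}(i), $b_g$ is a Laurent polynomial in the $x_k$. Choose $g'\in\NN^\ell$ such that $b_gx^{g'}$ is a polynomial. Its monomials are MV basis vectors, so its expansion into monomials is the expansion in Equation~\ref{eq:product}. Dividing by $x^{g'}$ shows that $b_g$ has the form required of a pointed family.

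If $g'\in\NN^\ell$ is supported on the frozen indices, then $b_{g+g'}=b_gx^{g'}$ by Lemma~\ref{lem:vanish}(b). So for arbitrary $g\in M$ we may put $b_g=x^{-g'}b_{g+g'}$, using any such $g'$ with $g+g'\in M_+$. Neither the structure constants nor the admissibility of a triple is affected by these translations. Hence the extended family is admissible.
\end{proof}

\begin{lemma}\label{lem:anchor}
For $g=\ve_k-\ve_{k^-}$ we have $b_g=\vartheta_g=\xi_k$.
\end{lemma}

\begin{proof}
The cluster variable $\xi_k$ is a theta function. Order $M$ lexicographically, comparing last coordinates first. By Lemma~\ref{lem:linear}(iii), the index of a theta function is its largest exponent. By Theorem~\ref{thm:cluster}(iii) and induction, $\xi_k$ is the sum of $x_k/x_{k^-}$ and a Laurent polynomial in $x_1,\dots,x_{k-1}$. So $\xi_k=\vartheta_g$.

The expansion of $\xi_k$ in the pointed family $(b_g)$ has the form $b_g+\sum_{d\ne0}c_db_{g+v(d)}$. Since $\xi_k\in\CC[U]$, only terms with $g+v(d)\in M_+$ occur. But the Lusztig datum of $g$ is $\ve_k$, and that of $v(d)$ has at least two negative entries. So $\xi_k=b_g$.
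\end{proof}

\begin{theorem}\label{thm:main}
For every $g\in M$ we have $b_g=\vartheta_g$. The theta function $\vartheta_g$ lies in $\CC[U]$ if and only if $g\in M_+$, and then it is the basis vector of the MV cycle $Z_g$.
\end{theorem}

\begin{proof}
Both families are pointed and admissible. They agree on $\NN^\ell$ by Theorem~\ref{thm:GHKK}(i) and Proposition~\ref{prop:pointed}. They agree on each $\ve_{j^+}-\ve_j$ by Lemma~\ref{lem:anchor}. So they are equal by Proposition~\ref{prop:rigid}. The second statement holds because a pointed family is linearly independent and $(b_g)_{g\in M_+}$ spans $\CC[U]$.
\end{proof}

\chapter{Case studies}

In this chapter we return to the comparison with the dual semicanonical basis. When $G$ is simply laced, we say as in \cite{Dra} that an MV cycle $Z$ and a component $Y$ of Lusztig's nilpotent variety \emph{correspond} if they have the same Lusztig datum, or equivalently the same polytope.

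We use the algebra map $D$ of \cite{BKK} from $\CC[U]$ to measures. The measure $D(b_Z)$ is the Duistermaat--Heckman measure of $Z$ \cite[Theorem 10.2]{BKK}, so it is positive and nonzero. The measure $D(c_Y)$ is computed from the composition series of a general module in $Y$.

\section{Case 1: Cluster monomials}

\begin{corollary}\label{cor:AK}
In every type, the MV basis contains all cluster monomials. If $G$ is simply laced and $c_Y$ is a cluster monomial, then $c_Y=b_Z$ for the corresponding MV cycle $Z$.
\end{corollary}

\begin{proof}
A cluster monomial is a theta function lying in $\CC[U]$, so Theorem~\ref{thm:main} applies. A vector that belongs to two perfect bases has the same string data in both. Its two labels therefore correspond.
\end{proof}

\section{Case 2: An infinite family in $A_5$}

Take $G=SL_6$, and the reduced word obtained by repeating $(2,4,1,3,5)$ three times. Then $k^+=k+5$ for $k\le10$, and the indices $11,\dots,15$ are frozen. Put $f=x_{11}x_{12}$.

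Let $Y_1$ be the component studied in \cite[\S6.4]{Dra}. Its general points form a one-parameter family of modules $M_a$ of dimension vector $(1,2,2,2,1)$. The socle of $M_a$ is $S_2\oplus S_4$, and the quotient by the socle is
\[
(3\leftarrow4\to5)\oplus(1\leftarrow2\to3).
\]
These four pieces have dimension vectors $\beta_1,\beta_2,\beta_{11},\beta_{12}$, and they are the Harder--Narasimhan subquotients of $M_a$ for our reduced word. By \cite{BKT} (see \cite[Theorem 1.1]{BKK}), $Y_1$ has Lusztig datum $\ve_1+\ve_2+\ve_{11}+\ve_{12}$. It therefore corresponds to $Z_g$, where
\[
g=\ve_1+\ve_2-\ve_6-\ve_7+\ve_{11}+\ve_{12}.
\]

We use two facts from \cite[\S\S6.4--6.5]{Dra}: that $c_{Y_1}=b_g$, and that the direct sums $M_a\oplus M_{a'}$ are dense in a component. By \cite{CBS}, the second fact implies that the sums of $k$ modules $M_a$ are dense in a component $Y_k$, for every $k$. Lusztig data add under direct sums, and the associated functions multiply \cite{GLS05}. So $Y_k$ corresponds to $Z_k:=Z_{kg}$, and
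\begin{equation}\label{eq:power}
c_{Y_k}=b_g^{\,k}.
\end{equation}

We also need the following description of theta functions on an imaginary ray. It is \cite[Theorem 3.3]{RS}, and it also follows from \cite{MQ} and \cite[Proposition 4.2]{MSW}.

\begin{theorem}\label{thm:affine}
Consider a seed whose vectors $v_k$ are linearly independent, and whose mutable part is an orientation of an affine diagram of type $D$ with minimal imaginary root $\delta$. Suppose that $2g+v(\delta)$ is supported on the frozen indices, and put $f=x^{2g+v(\delta)}$. Then
\[
\vartheta_g^2=\vartheta_{2g}+2f,\qquad
\vartheta_g\vartheta_{kg}=\vartheta_{(k+1)g}+f\,\vartheta_{(k-1)g}\quad(k\ge2).
\]
\end{theorem}

\begin{theorem}\label{thm:cheb}
For every $k\ge0$,
\[
c_{Y_k}=\sum_{0\le j\le k/2}\binom kj f^{\,j}\,b_{Z_{k-2j}} .
\]
For $k\ge2$, the measure $D(c_{Y_k})-D(b_{Z_k})$ is positive and nonzero.
\end{theorem}

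\begin{proof}
By Theorem~\ref{thm:main}, $b_{Z_k}=\vartheta_{kg}$. This function lies in $\CC[U]$, so its Laurent expansion contains no negative power of a frozen variable. The exponents of $x_{13},x_{14},x_{15}$ in $x^{kg+v(d)}$ are $-d_8,-d_9,-d_{10}$. Hence only terms with $d_8=d_9=d_{10}=0$ occur. Setting $x^{v_8},x^{v_9},x^{v_{10}}$ to zero in the scattering diagram gives the scattering diagram of the seed in which $8,9,10$ are frozen. So we may compute $\vartheta_{kg}$ in that seed.

Now mutate at $1$ and at $2$. The exchange matrix changes as follows.
\[
\begin{array}{c|l|l}
j&v_j&\text{after mutation}\\ \hline
1&\ve_3+\ve_4-\ve_6&-\ve_3-\ve_4+\ve_6\\
2&\ve_4+\ve_5-\ve_7&-\ve_4-\ve_5+\ve_7\\
3&-\ve_1+\ve_6-\ve_8&\ve_1-\ve_8\\
4&-\ve_1-\ve_2+\ve_6+\ve_7-\ve_9&\ve_1+\ve_2-\ve_9\\
5&-\ve_2+\ve_7-\ve_{10}&\ve_2-\ve_{10}\\
6&\ve_1-\ve_3-\ve_4+\ve_8+\ve_9-\ve_{11}&-\ve_1+\ve_8+\ve_9-\ve_{11}\\
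7&\ve_2-\ve_4-\ve_5+\ve_9+\ve_{10}-\ve_{12}&-\ve_2+\ve_9+\ve_{10}-\ve_{12}
\end{array}
\]
The new mutable part is a tree of affine type $D_6$, with $\delta=(2,2,1,2,1,1,1)$.

Theta functions are preserved by mutation, and their indices change by the $g$-vector rule \cite[Proposition 3.6]{GHKK}. When $g_j\ge0$, mutation at $j$ sends $g$ to $g-2g_j\ve_j+g_j[v_j]_+$, where $[\,\cdot\,]_+$ is the coordinatewise positive part. So $kg$ becomes $kg^\sharp$, where
\[
g^\sharp=-\ve_1-\ve_2+\ve_3+2\ve_4+\ve_5-\ve_6-\ve_7+\ve_{11}+\ve_{12}.
\]
The last column of the table gives $2g^\sharp+v(\delta)=\ve_{11}+\ve_{12}$. Thus Theorem~\ref{thm:affine} applies, with $f=x_{11}x_{12}$.

Write formally $b_g=z_1+z_2$ with $z_1z_2=f$. The recursion gives $b_{Z_k}=z_1^k+z_2^k$ for $k\ge1$, while $b_{Z_0}=1$. The formula now follows from Equation~\ref{eq:power} and the binomial theorem. Finally, each $f^jb_{Z_{k-2j}}$ is an MV basis vector, so its measure is positive and nonzero.
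\end{proof}

\section{Case 3: All simply-laced groups}

\begin{theorem}\label{thm:class}
Let $G$ be simply laced. The following are equivalent.
\begin{enumerate}
\item[(i)] $B(\Gr)=B(\Lambda)$.
\item[(ii)] $D(b_Z)=D(c_Y)$ whenever $Z$ and $Y$ correspond.
\item[(iii)] $G$ has type $A_r$ with $r\le4$.
\end{enumerate}
\end{theorem}

\begin{proof}
In the types listed in (iii) the cluster algebra is of finite type, and $B(\Lambda)$ consists of the cluster monomials \cite{GLS05,GLS06}. Corollary~\ref{cor:AK} then gives (i). If (i) holds, then corresponding vectors are equal, which gives (ii).

Every other simply-laced diagram contains $A_5$ or $D_4$. In type $A_5$, (ii) fails by Theorem~\ref{thm:cheb}. In type $D_4$ there is a corresponding pair for which $c_Y-b_Z$ is twice an MV basis vector \cite[Proposition 7.3]{BGL}, so (ii) fails there too.

Finally, suppose that $\nu$ is supported on a subdiagram. The stable MV cycles of weight $\nu$, and the modules of dimension vector $\nu$, are those of the Levi subgroup. So are their polytopes and their measures. Hence (ii) fails for every $G$ not listed in (iii).
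\end{proof}

\section*{Index of Notation}

\begin{tabular}{ll}
$J$, $k^\pm$ & mutable indices; next and previous occurrence of a letter\\
$g$, $n$, $m$ & $g$-vector, Lusztig datum and valuation vector, with $g=Em$\\
$M\supset M_+$ & all $g$-vectors; those with $n\in\NN^\ell$\\
$v_k$, $v(d)$, $\langle d,q\rangle$ & exchange columns, their combinations, and the pairing\\
$x_k$, $A_k$ & flag minors on $U$ and on $U^\vee$\\
$\Zo_g\subset Z_g$ & Lusztig stratum and its MV cycle\\
$b_g$, $\vartheta_g$, $c_Y$ & MV, theta and dual semicanonical basis vectors\\
$\cX$, $F_k$, $\Sigma_k$ & fusion family, its polynomials, and their small roots
\end{tabular}

\end{document}
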